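# Activated scaling and infinite randomness for the strong–disorder renormalization group in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the strong–disorder renormalization group of the random transverse–field Ising model on $\mathbb Z^2$, started at its critical point, flows to infinite randomness, as predicted numerically by O. Motrunich, S.-C. Mau, D. Huse and D. Fisher. For arbitrarily weak continuous disorder, the last energy scale in a box of size $L$ is $e^{-\Gamma_L}$ with $L^\psi\le\Gamma_L=O(L)$, where $\psi>0$ is universal. Moreover, the density of clusters at energy $e^{-\Gamma}$ lies between two negative powers of $\Gamma$, and the logarithms of the renormalized couplings spread over a range at least of order $\Gamma$.

## 1. Introduction

Take a finite graph with a *field* $h_i\in(0,1]$ at each vertex and a *bond* $J_{ij}\in(0,1]$ on each edge, and put $J_{ij}=0$ for the other pairs. Regard each vertex as a *cluster*. The strong–disorder renormalization group (RG) repeatedly *decimates* the largest remaining parameter $\Omega$:

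- if $\Omega=J_{ij}$, the clusters $i,j$ are replaced by their union, with field $h_ih_j/J_{ij}$ and bonds $\max(J_{ik},J_{jk})$;
- if $\Omega=h_i$, the cluster $i$ is deleted and each $J_{jk}$ becomes $\max(J_{jk},J_{ij}J_{ik}/h_i)$.

In a tie, bonds go first. The system *at scale* $\Gamma$ is what remains after all decimations with $\Omega\ge e^{-\Gamma}$.

On a chain, the clusters and bonds at scale $\Gamma$ are the slopes between the $\Gamma$–extrema of a random walk [Fi], [LMF]. Their statistics in the Brownian limit were determined by Neveu and Pitman [NP] at criticality, and by Faggionato [Fa] away from it. In particular the critical chain flows to *infinite randomness*: the logarithms of the couplings spread without bound, and $\log(1/\Omega)$ grows as a power of the length. This property is what makes the RG self–consistent.

In two dimensions the decimation destroys the lattice and correlates the couplings, and no renewal structure is left. Motrunich, Mau, Huse and Fisher [MMHF] asked whether infinite randomness occurs there, and found numerically that it does. Later support is numerical or relies on approximations [KI], [PMC], and we know of no proof. Here we prove that at the critical point on $\mathbb Z^2$ the scaling is activated, with a universal positive lower bound on the exponent (see Theorem 1). In Section 6 (see Theorem 2) we deduce the polynomial decay of the cluster density and the broadening of the couplings. These are theorems about the recursion above. We do not estimate how well it approximates the quantum Hamiltonian.

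Our proof identifies the RG with the growth phase of the Goemans–Williamson algorithm for prize–collecting Steiner trees [GW]. A shortest–path form of the RG appears in [KI], and a related merging process is studied in [MS]. We borrow the pruning and the degree count of [GW] to obtain a *skeleton*, a tree along which local improvements of the disorder add up exactly. Then there are two cases.

If large connected structures have probability bounded below on many scales, skeletons of diameter $L$ have at least $L^{1+c}$ vertices, by the method of Bishop and Jones [BJ]. A change of measure as in [CCFS] turns the excess into a large value of $\Gamma_L$. Superlinear length is used in a similar way for the planar random field Ising model [DX], [AHP]. If instead such structures are rare on most scales, we show that they must cross barriers whose height grows as a power of the scale.

## 2. Activated scaling at the critical point

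Let $(\xi_v)$ and $(\eta_e)$ be independent i.i.d. families of nonnegative variables, indexed by the vertices and the edges of $\mathbb Z^2$. We assume throughout that both have an exponential moment and that the law of $\xi_v$ has no atoms. The $\eta_e$ may be constant. Given $\lambda\in\mathbb R$ we set
$$h_v=e^{-b_v},\quad J_e=e^{-g_e},\qquad b_v=\xi_v+\max(\lambda,0),\quad g_e=\eta_e+\max(-\lambda,0).\tag{2.1}$$
Thus $\lambda$ multiplies the ratio of bonds to fields by $e^\lambda$. Uniformly distributed fields and bonds are included.

Let $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$, and let $\Gamma_L$ be the scale of the last decimation in $\Lambda_L$. The magnetization and the critical point of the RG are
$$m(\lambda)=\lim_{\Gamma\to\infty}\lim_{L\to\infty}\mathbf P(0\text{ belongs to a cluster of }\Lambda_L\text{ at scale }\Gamma),\qquad \lambda_c=\inf\{\lambda:m(\lambda)>0\}.$$
Lemmas 1 and 2 show that the limits are monotone and that $m$ is nondecreasing.

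Distances and diameters refer to the sup norm unless stated otherwise. Positive constants $c,C$ are absolute, while $c',C'$ may depend on the laws and on $\lambda$.

### 2.1. The decimation as a growth process

A *network* is a finite graph with numbers $b_v\ge0$ on the vertices and $g_e\ge0$ on the edges. It evolves in continuous time. At each time some vertices are *active*, and $r_v(t)$ is the time that $v$ has spent active up to $t$. The *gap* of the edge $e=uv$ is
$$g_e(t)=\bigl(g_e-\tfrac12r_u(t)-\tfrac12r_v(t)\bigr)^+ .$$
We write $b(U)$, $g(A)$, $g(A,t)$ for the sums over a vertex set $U$ or an edge set $A$. An edge is *open* when its gap is zero, and the components of the open edges are called *blocks*. The *life* of a block $K$ at time $t$ is
$$b(K)-\int_0^t\#\{\text{active blocks at time }s\text{ contained in }K\}\,ds .$$
A block, and each of its vertices, is active when its life is positive.

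So an active block spends life at unit rate, and lives add when blocks merge. The evolution is linear between *events*, at which an edge opens or a life runs out. There are finitely many events, since the number of active blocks never increases. We put $r_v=r_v(\infty)$. The state at any time is again a network, once the life of each block is shared among its vertices.

Each finite $\Lambda\subset\mathbb Z^2$ is a network through (2.1). We write $\mathcal S\le\mathcal S'$ if $\mathcal S$ is a subgraph of $\mathcal S'$ on which $b\le b'$ and $g\ge g'$.

**Lemma 1.**

(i) *If $U$ is a union of blocks at all times before $t$, then on $[0,t]$ the functions $r_v$, $v\in U$, are those of the network induced on $U$.*

(ii) *A block active at time $t$ contains a vertex active throughout $[0,t]$. A block created at time $t$ contains a vertex active throughout $[0,t)$. If $v$ is active throughout $[0,t)$, its block $K$ at time $t$ has life at most $b(K)-t$ and contains every vertex at $g$–distance at most $t/2$ from $v$.*

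(iii) *Let $\mathcal S\le\mathcal S'$. At all times $g_e(t)\ge g'_e(t)$, and vertices active in $\mathcal S$ are active in $\mathcal S'$. Moreover each block of $\mathcal S'$ has nonnegative* excess, *defined as its life minus the total life of the blocks of $\mathcal S$ inside it.*

(iv) *On a fixed graph, $r_v$ is a continuous function of $(b,g)$.*

*Proof.* In (i), no edge leaving $U$ is open before $t$. The first claim in (ii) follows by induction on the events, because an active block can only be formed from parts of which one has positive life. The second holds because an edge opening at $t>0$ has an endpoint active just before $t$. For the third, the block of $v$ spends life at rate $1$ and advances along any given path at speed at least $1/2$.

For (iii), assume the claims at some time and go to the next event of either network. Meanwhile the gaps stay ordered. The excess of a block $K'$ has derivative
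$$\#\{\text{active blocks of }\mathcal S\text{ in }K'\}-\mathbf 1\{K'\text{ active}\}.\tag{2.2}$$
If this is negative, the excess equals the life of $K'$, so it stays nonnegative. At a merger excesses add. Nonnegative excess implies the claim on active vertices.

For (iv), take a convergent sequence of data. Suppose that at time $t$ the $r_v(t)$ converge, and so does the total life inside each block $K$ of the limit process. This is true for $t=0$. If $K$ is inactive, all approximating activity in $K$ stops within time $o(1)$. If $K$ is active, an approximating block inside it has life bounded below, and absorbs $K$ within time $o(1)$. The processes then run at equal rates until $o(1)$ before the next event of the limit. Hence the supposition holds at that event too, and we conclude by induction. ∎

**Lemma 2.** *The clusters at scale $\Gamma$ correspond bijectively to the active blocks at time $\Gamma$. A cluster consists of the vertices of its block that are active throughout $[0,\Gamma]$, and the block has life $\log(1/h_i)-\Gamma$. The path metric on clusters with lengths $\log(1/J_{ij})-\Gamma$ equals the path metric on active blocks with lengths $g_e(\Gamma)$. In particular $\Gamma_L=\max_v r_v$ in the network $\Lambda_L$.*

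*Proof.* On both sides we have a set of points with lives and a metric $d$, and the initial data agree. We check that they evolve by the same rule.

As long as $s$ exceeds no life and no distance, after time $s$ the lives have decreased by $s$ and the metric is
$$\min\sum_k\bigl(d(i_k,i_{k+1})-s\bigr),$$
the minimum being over chains of distinct points with given ends. For the RG this holds because every length decreases by $s$. For the growth process, view each edge as a segment whose length is its gap. In time $s$ each active block contracts the ball of radius $s/2$ around it, absorbing inactive blocks at no cost. This gives the same formula.

When a life or a distance vanishes, the growth process identifies the points at distance zero and adds their lives. It then discards the points with zero life, leaving the other distances unchanged. The RG does the same. A bond decimation contracts an edge of length zero and adds the two lives. A field decimation removes $i$ and gives the pair $jk$ the sum of the lengths of $ji$ and $ik$, if this is shorter. ∎

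### 2.2. Skeletons

**Lemma 3.** *Let $\gamma$ be a path from $x$ to $y\ne x$ in a network $\mathcal S$. There is a tree $\mathcal T\ni x,y$, contained in the union of the final blocks that meet $\gamma$, such that:*

(i) *at each time, the blocks of the network $\mathcal T$ are the nonempty traces of the blocks of $\mathcal S$, with the same lives;*

(ii) *$g(\mathcal T,\infty)\le g(\gamma,\infty)$;*

(iii) *at least two edges of $\mathcal T$ leave every inactive block of $\mathcal T$ that contains neither $x$ nor $y$;*

(iv) *if $u$ is active throughout $[0,t)$ and its block at time $t$ meets $\mathcal T$, then $u\in\mathcal T$.*

We call $\mathcal T$ a *skeleton* with ends $x,y$.

*Proof.* Go through the edges in the order in which they open, keeping those that close no cycle. Every block, at every time, is connected in the resulting forest. Take the trees that meet $\gamma$ and join them into one tree by edges of $\gamma$. This tree satisfies (i) and (ii).

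If a block $K$ violates (iii) at time $s$, delete it. Before $s$ it has not interacted with the rest. After $s$ it has no life and connects nothing. So (i) and (ii) persist. Repeat until (iii) holds.

Finally, a vertex $u$ as in (iv) lies in the initial tree. It can only be deleted with a block that is inactive at a time $s\ge t$. Whatever remained of the block of $u$ at time $t$ would be deleted with it. ∎

The next lemma is our main deterministic tool.

**Lemma 4.** *Let $\mathcal T$ be a skeleton of $\mathcal S$ with ends $x,y$. Then*
$$g(\mathcal T)-g(\mathcal T,\infty)\le b(\mathcal T).\tag{2.3}$$
*Let $\mathcal S'\ge\mathcal S$, and let $\mathcal B\le\mathcal S'$ be a possibly empty network disjoint from $\mathcal T$. Let $I$ be the set of times at which some active block of $\mathcal B$ lies in a block of $\mathcal S'$ that meets $\mathcal T$. Then*
$$b'(\mathcal T)-b(\mathcal T)+|I|\le g(\mathcal T,\infty)+\tfrac12(r'_x-r_x)+\tfrac12(r'_y-r_y).\tag{2.4}$$

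*Proof.* Put $w_v=1-\frac12\deg_{\mathcal T}(v)$. A subtree $K$ left by $d(K)$ edges of $\mathcal T$ has $w(K)=1-d(K)/2$. By Lemma 3(iii),
$$w(K)\le\tfrac12|K\cap\{x,y\}|\quad\text{for every inactive block }K\text{ of }\mathcal T.\tag{2.5}$$
Let $n(t)$ be the number of active components of the open edges of $\mathcal T$. The sum $g(\mathcal T,t)$ decreases at rate $\sum_{K\text{ active}}d(K)/2$. Therefore
$$\int_0^\infty n\,dt=g(\mathcal T)-g(\mathcal T,\infty)+\sum_{v\in\mathcal T}w_vr_v.\tag{2.6}$$
The left side equals $b(\mathcal T)$. Since $w(\mathcal T)=1$, by (2.5) the active vertices have nonnegative total weight at each time. So the last sum is nonnegative, which proves (2.3).

Identity (2.6) also holds when activity and gaps on $\mathcal T$ are taken from $\mathcal S'$. Call $n'$ the corresponding count. The vertices of $\mathcal T$ that are active in $\mathcal S'$ but not in $\mathcal S$ form a union of inactive blocks of $\mathcal T$. Subtracting the two identities and using (2.5), we find that $\int(n'-n)\,dt$ is at most the right side of (2.4).

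Now apply Lemma 1(iii) to $\mathcal T\sqcup\mathcal B\le\mathcal S'$. Let $e(t)$ be the total excess of the blocks of $\mathcal S'$ that meet $\mathcal T$. Then $e(0)\ge b'(\mathcal T)-b(\mathcal T)$, $e(\infty)=0$, and the jumps of $e$ are nonnegative. At most $n'$ of these blocks are active, so (2.2) gives $\dot e\ge n+\mathbf 1_I-n'$. Integration yields (2.4). ∎

### 2.3. Crossing probabilities

Let $E(\Lambda,\ell)$ be the event that the network $\Lambda$ eventually has a block of diameter at least $\ell$, and put
$$\pi(\ell)=\mathbf P\bigl(E(\Lambda_{3\ell},\ell)\bigr).$$
By Lemma 1, $E(\Lambda,\ell)$ is closed and increasing in the data $\omega=(b,-g)$, and increasing in $\Lambda$. As in [AL],
$$E(\Lambda,\ell)\subset\bigcup_{z\in\ell\mathbb Z^2}E\bigl(\Lambda\cap(z+\Lambda_{3\ell}),\ell\bigr),\qquad\text{so that}\quad \mathbf P(E(\Lambda_{M\ell},\ell))\le CM^2\pi(\ell).\tag{2.7}$$
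Indeed, the first block of diameter at least $\ell$ is assembled from pieces of diameter less than $\ell$, which are earlier blocks or, at time $0$, single vertices. Adding them one at a time along open edges gives a set with diameter in $[\ell,2\ell]$, to which Lemma 1(i) applies.

We use two standard facts.

**(P)** There is an absolute $\delta\in(0,1/2)$ with the following property. Let each site of $\mathbb Z^2$ be good with probability at least $1-\delta$, independently for sites at mutual distances larger than $25$. With probability at least $1-e^{-n}$, every finite $*$–connected set that contains $0$ and has at least $n$ sites is at least half good. With positive probability, $0$ lies in an infinite connected set of good sites. Both statements follow by counting lattice animals.

**(S)** Let $G_1,\dots,G_N$ be increasing events of probability at least $p_0$, depending on disjoint sets of variables. Mark each index with probability $p$, independently and independently of $\omega$. There is $\omega'\ge\omega$, modified only on the marked sets of variables and belonging to every marked $G_i$, such that for every event $F$
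$$\mathbf P(\omega'\in F)^2\le e^{Np^2/p_0}\,\mathbf P(\omega\in F).$$
To see this, give the marked variables their law conditioned on $G_i$. By the Harris inequality and Strassen's theorem, this can be done monotonically. The law of $\omega'$ has density $\prod_i(1-p+p\mathbf 1_{G_i}/\mathbf P(G_i))$, and we apply Cauchy–Schwarz.

Since $\xi_v$ has no atoms, we can fix $q$ and $a>0$ with
$$\mathbf P(\xi_v>q)=\delta,\qquad\mathbf P(\xi_v>q+a)=\delta/2 .$$

The following propositions are proved in Sections 7, 4 and 5, respectively.

**Proposition 1.** *The critical point $\lambda_c$ is finite. At $\lambda=\lambda_c$, for all large $L$,*
$$\pi(L)\ge L^{-200},\qquad\mathbf P(\Gamma_L\le C'L)\ge\delta/2 .$$

**Proposition 2.** *For each $\varepsilon>0$ there is $\alpha>0$, depending only on $\varepsilon$, such that the following holds for large $L$. If $\pi(\ell)>\varepsilon$ for $N$ powers of two $\ell\le\sqrt L$, then*
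$$\mathbf P\bigl(\Gamma_{5L}\ge a\alpha e^{\alpha N}\bigr)^{1/2}\ge c\bigl(\pi(L)-e^{-L^{1/3}}\bigr).$$

**Proposition 3.** *There are absolute constants $\varepsilon_0>0$ and $\kappa$, a power of two, such that the following holds for large $L$. If $N\ge1$ integers $k\ge1$ satisfy $\kappa^{k+1}\le\sqrt L$ and $\pi(\kappa^k),\pi(\kappa^{k+1})\le\varepsilon_0$, then*
$$\mathbf P\bigl(\Gamma_{3L}\ge c'2^N\bigr)\ge\pi(L)-e^{-L^{1/3}}.$$

### 2.4. The scale of the last decimation

**Theorem 1.** *There is an absolute constant $\psi>0$ such that, at $\lambda=\lambda_c$,*
$$\mathbf P(\Gamma_L<L^\psi)\le e^{-L}\quad\text{for all large }L,\qquad\qquad \mathbf P(\Gamma_L>t)\le C'L^2/t^2\quad\text{for all }L,t\ge1.$$

*Proof.* Let $n=\lfloor\log_\kappa\sqrt L\rfloor$. If $\pi(\kappa^k)>\varepsilon_0$ for at least $n/4$ indices $k\in[1,n]$, apply Proposition 2. Otherwise Proposition 3 applies with $N\ge n/2-1$. In both cases Proposition 1 gives an absolute $\theta>0$ such that
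$$\mathbf P(\Gamma_{5L}\ge L^\theta)\ge L^{-401}\quad\text{for large }L.$$
For large $R$ take $L=\lfloor R^{1/404}\rfloor$. Then $\Lambda_R$ contains at least $RL^{401}$ disjoint translates of $\Lambda_{5L}$. Monotonicity and independence give $\mathbf P(\Gamma_R<L^\theta)\le e^{-R}$. This is the first claim with $\psi=\theta/405$.

In the same way, for large $R\ge L$,
$$\delta/2\le\mathbf P(\Gamma_R\le C'R)\le\exp\bigl\{-c(R/L)^2\,\mathbf P(\Gamma_L>C'R)\bigr\},$$
which gives the second claim. ∎

## 3. Comparison with the chain and with the numerical RG

On $\mathbb Z$, consider the path with successive increments $b_v,-g_{v,v+1},b_{v+1},\dots$ A decimation merges its smallest slope with the two adjacent ones, so the clusters at scale $\Gamma$ are its upward $\Gamma$–slopes. For Brownian motion with drift $\mu$, their density is $\mu^2/(2\sinh^2\mu\Gamma)$ by [Fa, Proposition 1 and Theorem 1]. It decays exponentially off criticality, and tends to $1/(2\Gamma^2)$ as $\mu\to0$.

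In the plane, a conventional critical point with dynamical exponent $z<\infty$ would have $\Gamma_L\approx z\log L$ and cluster density about $e^{-2\Gamma/z}$. The prediction of [MMHF, Section III] is instead that $\Gamma_L\approx L^{\psi_*}$ for some $\psi_*\in(0,1)$, that the density is about $\Gamma^{-2/\psi_*}$, and that $\log(\Omega/h)$ and $\log(\Omega/J)$ are of order $\Gamma$.

Theorems 1 and 2 exclude the conventional behavior for all the laws considered here, however narrow, and establish these predictions in the form of bounds. The numerical estimates are $\psi_*=0.42\pm0.06$ [MMHF] and $0.52\pm0.04$ [PMC], and our $\psi$ is far smaller. We do not prove that $\psi_*$ exists, that the rescaled laws converge, or that $m(\lambda_c)=0$.

## 4. Proof of Proposition 2 via the traveling salesman theorem

In this section trees are drawn in the plane, and distances between points and lines are Euclidean. For a dyadic square $Q$ of side $|Q|$, let $tQ$ be the concentric square of side $t|Q|$. Let $\beta_X(Q)|Q|$ be the width of the narrowest strip containing $X\cap3Q$. Jones' theorem [J] states that every compact connected $X\subset\mathbb R^2$ satisfies
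$$\sum_Q\beta_X(Q)^2|Q|\le C\,\mathrm{length}(X).\tag{4.1}$$

### 4.1. Rough squares

Let $\ell\ge100$ be a power of two with $\pi(\ell)>\varepsilon$. A *hook* is a block created at some time $t$ in the network on a translate of $\Lambda_{3\ell}$, together with a *head*: one of its vertices that is active throughout $[0,t)$. By Lemmas 1(iii) and 3(iv), if that translate lies in $\Lambda$, then

$$\text{every skeleton of }\Lambda\text{ that meets the hook contains its head.}\tag{4.2}$$

With probability at least $\varepsilon$, the box $\Lambda_{3\ell}$ has a hook with a vertex at distance at least $\ell/2$ from the head. At the cost of a factor $c$ in probability, we can prescribe both points up to distance $\ell/100$. Given a line and a point on it, rotate this event by $0$ or $90$ degrees and translate it. We obtain a box within distance $10\ell$ of the point with the following property. With probability at least $c\varepsilon$, it has a hook whose head and another vertex lie on opposite sides of the line, each at distance at least $\ell/10$.

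Say that a hook *straddles* a segment if its box is within distance $11\ell$ of the segment, and its head and another vertex lie on opposite sides of the supporting line, each at distance larger than $\ell/20$. Let $A\ge1024$ be a power of two. A dyadic square $Q$ of side $A\ell$ is *rough* if every segment of length $A\ell/8$ in $\frac32Q$ is straddled. This event depends only on the data in $2Q$.

There are $CA^4$ segments whose endpoints approximate those of all such segments within $\ell/100$. Along each of them we can place $cA$ disjoint boxes as above. Hence $Q$ fails to be rough with probability at most $CA^4e^{-c\varepsilon A}$. Fix $A=A(\varepsilon)$ so that this is at most $\delta$.

**Lemma 5.** *Let $Q$ be rough, with $2Q\cap\mathbb Z^2\subset\Lambda$. If a skeleton $\mathcal T$ of $\Lambda$ meets $Q$ and leaves $2Q$, then $\mathcal T\cap2Q$ lies in no strip of width $\ell/20$.*

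*Proof.* Suppose it does. Take $p\in\mathcal T\cap Q$ and the line through $p$ parallel to the strip. On this line, consider the two segments at distance between $A\ell/8$ and $A\ell/4$ from $p$. The hooks that straddle them cut the strip on both sides of $p$. So $\mathcal T$ shares a vertex with one of them before leaving $2Q$. By (4.2) it contains the head, which lies in $2Q$ and outside the strip. ∎

### 4.2. The size of a skeleton

Below, $c_\varepsilon>0$ depends only on $\varepsilon$. Among the $N$ given scales select $\ell_1<\dots<\ell_M$ with $\ell_1\ge100$, $\ell_{i+1}\ge100A\ell_i$ and $M\ge c_\varepsilon N-C$. Put $s_i=A\ell_i$ and $\Lambda=\Lambda_{5L}$. By (P), outside an event of probability $e^{-L^{1/3}}$, every connected subgraph of $\Lambda$ of diameter at least $L/2$ has two properties:

- for each $i$, at least half of the dyadic squares of side $s_i$ that it meets are rough;
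- at least half of its vertices have $\xi_v\le q$.

Assume this, and assume $E(\Lambda_{3L},L)$. Then $\Lambda$ has a skeleton $\mathcal T$ with $g(\mathcal T,\infty)=0$, whose ends $x,y\in\Lambda_{3L}$ are at distance at least $L$. Let $n_i$ be the number of dyadic squares of side $s_i$ that it meets.

Lemma 5 applies to at least $n_i/2-CL/s_i$ of these squares, the subtracted term accounting for the boundary of $\Lambda$. It also applies to at least $cL/s_i$ of them, as one sees from a subpath of $\mathcal T$ starting at $x$. Hence it applies to at least $cn_i$ of them.

Let $X_i$ be the union of the boundaries of the $n_i$ squares. It is connected and has length at most $4n_is_i$. For $j>i$, each point of $\mathcal T$ is within $\ell_j/200$ of $X_i$. So $\beta_{X_i}(Q)\ge1/(25A)$ for every square $Q$ of side $s_j$ to which Lemma 5 applies. By (4.1),
$$n_is_i\ge c_\varepsilon\sum_{j>i}n_js_j .$$
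Since $n_Ms_M\ge cL$, iteration gives $n_1s_1\ge c_\varepsilon(1+c_\varepsilon)^{M}L$. A connected set of diameter at least $L$ that meets $n_1$ squares of side $s_1\le L$ has length at least $cn_1s_1$. Therefore
$$|\mathcal T|\ge L\max(1,4\alpha e^{\alpha N})$$
for a suitable $\alpha=\alpha(\varepsilon)>0$.

Finally apply (S) to the events $\{\xi_v>q+a\}$, $v\in\Lambda$, with $p=1/L$. Given $\omega$, the number of marked $v\in\mathcal T$ with $\xi_v\le q$ is binomial, with mean at least $|\mathcal T|/(2L)\ge1/2$. With probability at least $c$ it is at least $|\mathcal T|/(4L)$. In that case (2.4) gives
$$\Gamma_{5L}(\omega')\ge\tfrac12(r'_x+r'_y)\ge a\alpha e^{\alpha N}.$$
The factor in (S) is bounded by $C$, and Proposition 2 follows. ∎

## 5. Proof of Proposition 3 via barrier heights

### 5.1. Barriers

Given $\ell$, call a block *large* if its diameter is at least $\ell$. Let $r_v^\ell$ be the value of $r_v$ in the network $v+\Lambda_\ell$, and put
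$$g_e^\ell=\bigl(g_e-\tfrac12r_u^\ell-\tfrac12r_v^\ell\bigr)^+,\qquad e=uv.$$
By Lemma 1, in any network $\Lambda$,
$$r_v(t)\le r_v^\ell\quad\text{if }v\text{ belongs to no large block before }t.\tag{5.1}$$
Let $Y_\Lambda(t)$ be the amount of time in $[0,t]$ during which some large block of $\Lambda$ is active.

**Lemma 6.** *Suppose that $E(U,\ell)$ fails. Let $d(v)$ be the $g^\ell$–distance in $U$ from $v$ to the inner boundary $\partial U$. If $v\in U$ first belongs to a large block of $\Lambda$ at time $\tau_v<\infty$, then $Y_\Lambda(\tau_v)\ge2d(v)$.*

*Proof.* We use induction on $\tau=\tau_v$. No large block is contained in $U$. So at time $\tau$ we can follow an open path from $v$ until it first reaches either $\partial U$ or a vertex $u$ with $\tau_u<\tau$.

Edges between vertices $w$ with $\tau_w=\tau$ on this path have $g^\ell=0$, by (5.1). If no such $u$ is met, then $d(v)=0$. Otherwise $r_u(\tau)\le r_u^\ell+Y_\Lambda(\tau)-Y_\Lambda(\tau_u)$. Since the last edge is open,
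$$2d(v)\le2d(u)+Y_\Lambda(\tau)-Y_\Lambda(\tau_u)\le Y_\Lambda(\tau).\qquad∎$$

Define the *barrier* $D_z(\ell)$ to be $0$ on $E(z+\Lambda_{10\ell},\ell)$, and otherwise to be the $g^\ell$–distance from $z+\Lambda_\ell$ to $z+\partial\Lambda_{10\ell}$. It depends only on the data in $z+\Lambda_{11\ell}$. Let
$$T(\ell)=\max\{t\ge0:\mathbf P(D_0(\ell)<t)\le\delta\}.$$
By (P), the following holds outside an event of probability $CM^2e^{-M}$:

> $(*)$ every path in $\Lambda_{12M\ell}$ of diameter at least $M\ell$ meets at least $M/2$ boxes $z+\Lambda_\ell$, $z\in\ell\mathbb Z^2$, with $D_z(\ell)\ge T(\ell)$.

Together with Lemma 6, this gives for $M=\lfloor L/\ell\rfloor\ge1$
$$\mathbf P\bigl(E(\Lambda_{3L},L),\ Y_{\Lambda_{3L}}(\infty)\ge2T(\ell)\bigr)\ge\pi(L)-CM^2e^{-M}.\tag{5.2}$$
We fix a sufficiently large power of two $\kappa$ and put $\varepsilon_1=\kappa^{-3}$.

**Lemma 7.** *If $\pi(\ell)\le\varepsilon_1$, then $T(\kappa\ell)\ge2T(\ell)>0$.*

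*Proof.* The event $D_0(\ell)=0$ implies $E(\Lambda_{11\ell},\ell)$, which has probability less than $\delta$ by (2.7). So $T(\ell)>0$.

With probability at least $1-C\kappa^2(\varepsilon_1+e^{-\kappa})\ge1-\delta$, the event $E(\Lambda_{11\kappa\ell},\ell)$ fails and $(*)$ holds with $M=\kappa$. Then $g^{\kappa\ell}\ge g^\ell$ on $\Lambda_{10\kappa\ell}$, by (5.1). A path from $\Lambda_{\kappa\ell}$ to $\partial\Lambda_{10\kappa\ell}$ crosses $c\kappa$ disjoint annuli with barrier at least $T(\ell)$. Hence $D_0(\kappa\ell)\ge c\kappa T(\ell)\ge2T(\ell)$. ∎

### 5.2. Persistence of the barriers

The barriers can vanish on scales where $\pi$ is not small. The next lemma shows that they return at their former height whenever $\pi$ is small again.

**Lemma 8.** *There is an absolute $\varepsilon_0\in(0,\varepsilon_1]$ with the following property. Let $\ell\ge\kappa$ and $L\ge\kappa^2\ell$ be powers of $\kappa$. If $\pi(\kappa\ell)>\varepsilon_1$ and $\pi(L)\le\varepsilon_0$, then $T(L)\ge T(\ell)$.*

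We use the theorem of Köhler-Schindler and Tassion [KT]. For each $\rho\ge1$ there is an increasing homeomorphism $\varphi_\rho$ of $[0,1]$ with the following property. Consider any positively associated bond percolation that is invariant under the symmetries of $\mathbb Z^2$. If a $2n\times2\rho n$ rectangle is crossed in the short direction with probability $p$, it is crossed in the long direction with probability at least $\varphi_\rho(p)$.

*Proof of Lemma 8.* Put $T=T(\ell)$, $\ell'=\kappa\ell$ and $B=\Lambda_{3\ell'}$. We first construct a local increasing event that supplies life $2T$ to any skeleton passing nearby.

Let $\sigma$ be the first time at which $B$ has a block of diameter at least $\ell$. By (5.2), $\mathbf P(\sigma<\infty,\ Y_B(\infty)\ge2T)\ge\varepsilon_1/2$. Let $s$ be minimal with $\mathbf P(\sigma\le s)\ge\varepsilon_1/4$. Then
$$\mathbf P\bigl(\sigma\ge s,\ Y_B(\infty)\ge2T\bigr)\ge\varepsilon_1/4.$$
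Take a compact subset of this event with probability at least $\varepsilon_1/5$. Let $G^1$ be the closed increasing set of data on $B$ that dominate one of its elements.

Call an edge *wet* if it is open at time $s$ in the network on some translate of $B$. This percolation is invariant and positively associated. With probability at least $\varepsilon_1/4$ there is a wet path of diameter at least $\ell$ in $B$. Such a path crosses in the short direction one of $C\kappa^2$ fixed rectangles of size $2n\times6n$, where $n=\ell/16$.

Tile $\Lambda_{6\ell'}$ by horizontal strips of width $2n$, and also by vertical ones. Let $G^2$ be the event that each strip has a wet crossing in the long direction. By [KT] and the Harris inequality, $G=G^1\cap G^2$ has probability at least an absolute $p_0>0$. It is increasing and depends only on the data in $\Lambda_{12\ell'}$. On $G^2$ the crossings form a connected set, which meets every path of diameter at least $\ell$ in $\Lambda_{6\ell'}$.

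Now let $\Lambda=\Lambda_{13L}$ and $F=\{D_0(L)<T\}\setminus E(\Lambda,L)$. On $\Lambda_{10L}$ the final gaps of $\Lambda$ are at most $g^L$. So on $F$ there is a skeleton $\mathcal T\subset\Lambda_{11L}$ with ends $x\in\Lambda_L$ and $y\in\partial\Lambda_{10L}$, such that $g(\mathcal T,\infty)<T$.

Call $z\in\ell'\mathbb Z^2$ *useful* if it is at distance at least $2L$ from $x$ and $y$, and
$$3\ell'<\mathrm{dist}(z,\mathcal T)\le4\ell'.$$
There are at least $L/\ell'$ useful points. Indeed, suppose that the first coordinates of $x$ and $y$ differ by at least $9L$, the other case being symmetric. On each vertical grid line between them, at distance at least $2L$ from both, we find a useful point by moving upward from $\mathcal T$.

Suppose that the data in $z+\Lambda_{12\ell'}$ are increased so that the translate $G_z$ of $G$ occurs, for one useful $z$. We claim that $E(\Lambda,L)$ then occurs. Apply Lemma 4, taking for $\mathcal B$ the network on $z+B$ with the dominated data provided by $G^1$. Its large blocks exist only at times $t\ge s$, when the wet crossings join them to $\mathcal T$. Hence $|I|\ge2T$. The data in $x+\Lambda_L$ and $y+\Lambda_L$ have not changed. If $E(\Lambda,L)$ still failed, (5.1) would give $r'_x\le r_x^L\le r_x$, and likewise at $y$. Then (2.4) would give $2T\le g(\mathcal T,\infty)<T$. This proves the claim.

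Choose uniformly one of the $625$ classes of $\ell'\mathbb Z^2$ modulo $25\ell'$. Apply (S) with $p=\ell'/L$ to the events $G_z$, for $z\in\Lambda_{12L}$ in this class. Given $\omega\in F$, some useful point is marked with probability at least $c$, and then $\omega'\in E(\Lambda,L)$ by the claim and monotonicity. Thus $c\,\mathbf P(F)\le C\sqrt{\pi(L)}$ by (S) and (2.7). It follows that
$$\mathbf P(D_0(L)<T)\le C\sqrt{\pi(L)},\tag{5.3}$$
which is at most $\delta$ if $\varepsilon_0$ is small. ∎

*Proof of Proposition 3.* Call $k\ge1$ *low* if $\pi(\kappa^k)\le\varepsilon_0$, and write $T_k=T(\kappa^k)$. Let $i<k$ be low. Let $j\in[i,k]$ be maximal with $\pi(\kappa^i),\dots,\pi(\kappa^j)\le\varepsilon_1$. Lemma 7 gives $T_j\ge2^{j-i}T_i$. If $j<k$, then $k\ge j+2$ and Lemma 8 gives $T_k\ge T_j$.

So $T_k$ is nondecreasing along the low indices, and at least doubles between adjacent integers that are both low. It is positive at the first low index. Hence $T(\ell)\ge c'2^N$ for some $\ell\le\sqrt L$. We conclude by (5.2), since $\Gamma_{3L}\ge Y_{\Lambda_{3L}}(\infty)$. ∎

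## 6. The behavior of the couplings near the cutoff

Let $\mathcal N_L(s)$ be the number of clusters of $\Lambda_L$ at scale $s$. With $\Omega=e^{-s}$, let $\mathcal N_L^\varepsilon(s)$ count those whose field, or one of whose bonds, is at least $\Omega^{1+\varepsilon}$. Put
$$n_L(s)=\frac{\mathbf E\,\mathcal N_L(s)}{|\Lambda_L|},\qquad f_L(s,\varepsilon)=\frac{\mathbf E\,\mathcal N^\varepsilon_L(s)}{\mathbf E\,\mathcal N_L(s)} .$$

**Theorem 2.** *At $\lambda=\lambda_c$, for all $\Gamma\ge2$, $L\ge C'\Gamma^{1/\psi}$ and $\varepsilon\in(0,1]$,*
$$c'\,\Gamma^{-4/\psi}\le n_L(\Gamma)\le C'\,\Gamma^{-2},\tag{6.1}$$
$$\frac1{\log\Gamma}\int_1^\Gamma f_L(s,\varepsilon)\,\frac{ds}s\le C'\varepsilon.\tag{6.2}$$

In words, on logarithmic average over the scales, all but a fraction $O(\varepsilon)$ of the clusters have their field and all their bonds below $\Omega^{1+\varepsilon}$. In particular the ratios of the couplings to the cutoff tend to zero. This is the flow to infinite randomness.

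*Proof.* Call $v\in\Lambda_L$ *slow* if some vertex of $\Lambda_L$ within distance $c'\Gamma$ of $v$ is at $g$–distance larger than $\Gamma/2$. For small $c'$ this has probability exponentially small in $\Gamma$. By Lemma 1(ii), a block active at time $\Gamma$ contains a slow vertex, or has at least $c'\Gamma^2$ vertices, or equals $\Lambda_L$. Hence
$$\mathbf E\,\mathcal N_L(\Gamma)\le C'L^2\Gamma^{-2}+\mathbf P(\Gamma_L>\Gamma).$$
Theorem 1 now gives the upper bound in (6.1), for all $L,\Gamma\ge1$.

The expected total life per vertex at time $\Gamma$ is $\rho=\int_\Gamma^\infty n_L(s)\,ds$. Choose $R\le C'\Gamma^{1/\psi}$ with $\mathbf P(\Gamma_R\ge2\Gamma)\ge1/2$. The expected total life of $\Lambda_R$ at time $\Gamma$ is then at least $\Gamma/2$. Applying Lemma 1(iii) to disjoint translates of $\Lambda_R$, we get $\rho\ge c\Gamma/R^2$ for $L\ge R$.

Since $n_L$ is nonincreasing, the upper bound gives $\rho\le t\,n_L(\Gamma)+C'/t$ for every $t>0$. Taking $t=2C'/\rho$, we obtain $n_L(\Gamma)\ge c'\rho^2$. This proves (6.1).

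Let $s'=(1+2\varepsilon)s$. Call a block active at time $s$ *solitary* if at time $s'$ it lies in an active block that contains no other block active at time $s$. At most $2(\mathcal N_L(s)-\mathcal N_L(s'))$ of the blocks active at time $s$ are not solitary.

A solitary block has life larger than $2\varepsilon s$ at time $s$, and by time $s'$ it absorbs everything within gap distance $\varepsilon s$. By Lemma 2, its cluster is not counted in $\mathcal N_L^\varepsilon(s)$. Therefore
$$f_L(s,\varepsilon)\le2\Bigl(1-\frac{n_L(s')}{n_L(s)}\Bigr)\le2\log\frac{n_L(s)}{n_L(s')} .$$
The integral of the right side against $ds/s$ over $[1,\Gamma]$ telescopes, and is at most $2\log(1+2\varepsilon)\log(1/n_L(3\Gamma))$. Now (6.1) gives (6.2). ∎

## 7. Proof of Proposition 1

We prove two finite–size criteria.

**Lemma 9.** *Fix $\lambda_0\in\mathbb R$. For sufficiently large $\ell$ and $H$, depending on $\lambda_0$ and on the laws:*

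(i) *if $\lambda\le\lambda_0$ and $\pi(\ell)<\ell^{-200}$, then $m(\lambda)=0$;*

(ii) *if $\lambda\ge\lambda_0$ and $\mathbf P(\Gamma_\ell\le H\ell+1)<\delta/2$, then $m(\lambda)>0$.*

For fixed $\ell$, the first condition holds as $\lambda\to-\infty$ and the second as $\lambda\to+\infty$. So $\lambda_c$ is finite. Both probabilities refer to closed events, by Lemma 1(iv), and are therefore upper semicontinuous in $\lambda$. Hence the two strict inequalities define open sets of $\lambda$, and for large $\ell$ neither can hold at $\lambda_c$. This is Proposition 1.

### 7.1. Proof of Lemma 9(i)

First we show that
$$\mathbf P(D_0(\ell)<a)\le C\sqrt{\pi(\ell)}+C\ell^2e^{-\ell}.\tag{7.1}$$
We repeat the proof of (5.3) in $\Lambda_{13\ell}$, with single vertices in place of the events $G_z$. The skeleton has $g(\mathcal T,\infty)<a$, and contains a path of $\ell$ vertices at distance at least $2\ell$ from its ends. Outside an event of probability $C\ell^2e^{-\ell}$, half of these vertices have $\xi_v\le q$. By (2.4) and (5.1), raising one of them above $q+a$ forces $E(\Lambda_{13\ell},\ell)$. Then (S) with $p=1/\ell$ gives (7.1).

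Put $L=\ell^5$ and $\tau=\ell^3$. For $z\in L\mathbb Z^2$, call the cell $z+[0,L)^2$ *good* if every $z'\in\ell\mathbb Z^2\cap(z+\Lambda_{4L})$ satisfies
$$D_{z'}(\ell)\ge a,\qquad b(z'+\Lambda_{2\ell})\le\tau.$$
A cell is bad with probability at most $C\ell^{-92}$.

If the cell is good, then $E(z+\Lambda_{3L},\ell)$ fails by (2.7). Moreover, every path of diameter at least $L$ in $z+\Lambda_{3L}$ has $g^\ell$–length at least $caL/\ell\ge\tau$. By Lemma 6, in any network $\Lambda$, no vertex of $z+\Lambda_{2L}$ is in a large block by time $\tau$. At that time these vertices are inactive, by Lemma 1(ii), and the gaps between them are at least $g^\ell$, by (5.1).

Restart the evolution at time $\tau$, with gaps $\tilde g=g(\tau)$ and with numbers $\tilde b_v\le b_v$ that vanish on the good cells. Suppose that $0$ and $y$ end in the same block, with $|y|>4L$. By (2.3), a tree containing them satisfies $\tilde g(\mathcal T)\le\tilde b(\mathcal T)$.

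Let $\mathcal T$ meet $n$ cells. Each good one contributes at least $\tau$ to $\tilde g(\mathcal T)$ inside $z+\Lambda_{2L}$, and each edge is counted at most $25\le\tau$ times. Consequently
$$n\le\sum_{\text{cells met}}W_z,\qquad W_z=\mathbf 1\{\text{cell }z\text{ is bad}\}\bigl(1+b(\text{cell }z)\bigr).\tag{7.2}$$
By Cauchy–Schwarz, $\mathbf EW_z^3\le C'\ell^{-46}L^6=C'\ell^{-16}$, uniformly in $\lambda\le\lambda_0$.

Martin's theorem [M] concerns i.i.d. nonnegative weights $W$ on $\mathbb Z^2$ with $\int_0^\infty\mathbf P(W>t)^{1/2}dt<\infty$. It states that the maximal weight of a connected set of $n$ sites containing $0$, divided by $n$, converges a.s. to a constant that is at most $C$ times this integral. The integral is at most $C(\mathbf EW^3)^{1/3}$.

We apply it to the $121$ classes of cells modulo $11$, on each of which the $W_z$ are i.i.d. In each class, the cells met by $\mathcal T$ lie in a connected set of at most $Cn$ sites containing a fixed one. So for large $\ell$, almost surely (7.2) fails for all large $n$. The final block of $0$ then stays in a finite random set that does not depend on $\Lambda$. Its activity time is bounded by Lemma 1(ii), and $m(\lambda)=0$. ∎

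### 7.2. Proof of Lemma 9(ii)

By the exponential moment of $\eta_e$, we can choose $H$ so that the $g$–diameter of $\Lambda_{4\ell}$ is at most $H\ell/2$ with probability at least $1-\delta/2$, for large $\ell$ and all $\lambda\ge\lambda_0$. For $z\in(2\ell+1)\mathbb Z^2$, call the box $z+\Lambda_\ell$ *good* if this bound holds for $z+\Lambda_{4\ell}$, and the network $z+\Lambda_\ell$ is still active at time $H\ell+1$. By (P), with positive probability $\Lambda_\ell$ belongs to an infinite connected family of good boxes.

On its own, a good box has total life at least $1$ at time $H\ell$. In any sufficiently large network, it lies at that time in one block with its neighbors, by Lemma 1(ii). By Lemma 1(iii), $n$ connected good boxes thus produce a block with life at least $n$.

Hence, with positive probability, a fixed vertex of $\Lambda_\ell$ stays active for a time that tends to infinity with the network. By translation invariance and monotonicity, $m(\lambda)>0$. ∎
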